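\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\rig}{rig}
\DeclareMathOperator{\lk}{lk}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Ccal{\mathcal{C}}
\def\Ncal{\mathcal{N}}
\def\Tcal{\mathcal{T}}
\def\Ucal{\mathcal{U}}
\def\Vcal{\mathcal{V}}
\def\Zcal{\mathcal{Z}}
\def\Nbb{\mathbb{N}}
\def\Rbb{\mathbb{R}}
\def\Zbb{\mathbb{Z}}
\def\gv{\mathbf{g}}
\def\ov{\overline}

\begin{document}

\title[Gal's Conjecture for Torsion Classes and Arrangements]{Gal's Conjecture for Lattices of Torsion Classes and Hyperplane Arrangements}
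\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If a finite dimensional algebra has finitely many torsion classes, then the Hasse diagram of their lattice is the dual graph of a flag simplicial sphere. Oriented exchange graphs of quivers of finite type are examples. We prove that, over an algebraically closed field, this graph is always obtained from a cube by repeatedly truncating faces of codimension two. It follows that the $\gamma$-vector of the sphere counts the cliques of a graph, which confirms conjectures of Gal and of Nevo and Petersen for these spheres. We then prove that the $\gamma$-vector is nonnegative for every complete fan that can be produced by cutting one cone at a time with a hyperplane. This establishes Gal's conjecture for all simplicial hyperplane arrangements and, by way of congruence-uniformity, for finite lattices of torsion classes over any field. As an application, we give sharp bounds on the number of torsion classes of an algebra in terms of its numbers of simple modules and bricks.
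\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A finite dimensional algebra $\Lambda$ is \textbf{$\tau$-tilting finite} if its lattice of torsion classes $\tors(\Lambda)$ is finite (see \cite{dij}). The torsion classes then index the maximal cones of a complete simplicial fan $\Sigma(\Lambda)$, called the \textbf{$\gv$-vector fan}. For example, the cluster-tilted algebra of a quiver of finite type gives the oriented exchange graph of the quiver \cite{by}, a preprojective algebra of Dynkin type gives the weak order and the Coxeter fan \cite{mizuno}, and gentle algebras give the non-kissing lattices \cite{ppp}. Garver and McConville \cite{gm} showed that $\tors(\Lambda)$ is semidistributive. For two families of cluster-tilted algebras they also showed that it is congruence-uniform, meaning that it can be built from a point by doubling intervals. Demonet, Iyama, Reading, Reiten, and Thomas \cite{dirrt} extended this to all $\tau$-tilting finite algebras. Our aim is to find an equally elementary construction of the fan, and to use both constructions to control its face numbers. Precise definitions are postponed to the body of the paper.

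The $h$-polynomial of a simplicial sphere of dimension $n-1$ is symmetric, so it has a unique expansion
$$h(t)=\sum_{i=0}^{\lfloor n/2\rfloor}\gamma_i\,t^i(1+t)^{n-2i}.$$
Gal \cite{gal} conjectured that all $\gamma_i$ are nonnegative when the sphere is \textbf{flag} (i.e., every set of pairwise adjacent vertices is a face). For even $n$, the inequality $\gamma_{n/2}\ge0$ is the conjecture of Charney and Davis \cite{cd}. Nevo and Petersen \cite{np} conjectured further that $(\gamma_i)$ is the $f$-vector of a simplicial complex, and asked whether this complex can be chosen flag. The sphere underlying $\Sigma(\Lambda)$ is flag, and its $h$-polynomial counts torsion classes by their number of lower covers. These polynomials include the Eulerian and Narayana polynomials. They were shown to be unimodal by Aoki, Higashitani, Iyama, Kase, and Mizuno \cite{ahikm1}.

Gal's conjecture is known in dimension at most four \cite{do,gal}, for barycentric subdivisions \cite{karu06}, and, one type at a time, for Coxeter complexes \cite{stembridge}. It also holds for the duals of \textbf{2-truncated cubes}, which are the polytopes obtained from a cube by successively cutting off faces of codimension two \cite{bv}. Flag nestohedra \cite{bv} and generalized associahedra \cite{gorsky} are of this kind. Leung and Reiner \cite{lr} proved the Charney--Davis inequality for locally convex rational polytopal fans, among which are the rational simplicial hyperplane arrangements. See \cite{athanasiadis} for a survey. As far as we know, Gal's conjecture has remained open both for $\gv$-vector fans and for simplicial arrangements.

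Our first main result describes how $\gv$-vector fans are built. Let $\Lambda$ be $\tau$-tilting finite over an algebraically closed field, and let $I$ be an ideal contained in its radical. We prove that $\Sigma(\Lambda)$ is obtained from $\Sigma(\Lambda/I)$ by a sequence of edge subdivisions, each of which inserts the sum of two adjacent ray generators (see Theorem~\ref{thm_subdivision}). Taking $I$ to be the radical, we find that the Hasse diagram of $\tors(\Lambda)$ is the graph of a 2-truncated cube. That it is the graph of some polytope was shown in \cite{fei,ahikm1}, and the $\gv$-vector fans of rank two were classified in \cite{ahikm2}. By a theorem of Aisbett \cite{aisbett} and Volodin \cite{volodin}, the conjectures of Gal and of Nevo and Petersen follow for $\Sigma(\Lambda)$. The proof adapts the reduction algorithm for matrix problems \cite{drozd,cb,sergeichuk}. We keep only the generic outcome of each step, and we run the algorithm on all cones of a fan simultaneously.

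Our second main result does not involve algebras. Call a complete fan a \textbf{guillotine fan} if its maximal cones arise by cutting space in two with a hyperplane, cutting the pieces in two independently of each other, and so on. We prove that every guillotine fan has a nonnegative $\gamma$-vector (see Theorem~\ref{thm_guillotine}). The fan need not be rational, polytopal, or even simplicial, provided that one uses the toric $h$-polynomial. In particular, Gal's conjecture holds for every simplicial hyperplane arrangement (see Corollary~\ref{cor_arrangement}). The reason is that a single cut acts on toric $g$-polynomials in the way a simple reflection acts on the Kazhdan--Lusztig basis of a Hecke algebra.

This result also gives the lattice theory of \cite{gm,dirrt} an enumerative meaning. If the maximal cones of a fan form a lattice whose intervals are convex, then doubling an interval amounts to cutting some cones in two. Hence congruence-uniformity forces the $\gamma$-vector to be nonnegative (see Theorem~\ref{thm_cu}). This applies to $\tau$-tilting finite algebras over any field and to all lattice quotients of the weak order.

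In Section~\ref{sec_prelim}, we fix notation for fans and their $h$-polynomials and collect the facts about $\gv$-vector fans that we use.

In Section~\ref{sec_subdivision}, we introduce partial reductions and prove the subdivision theorem. We deduce that the $\gamma$-vector counts cliques, and we bound the number of torsion classes. The lemmas on partial reductions are proved in Section~\ref{sec_reductions}.

In Section~\ref{sec_guillotine}, we treat guillotine fans and hyperplane arrangements. This section is independent of the two preceding it. In Section~\ref{sec_cu}, we apply it to congruence-uniform lattices. Section~\ref{sec_aux} contains two auxiliary lemmas.

We do not prove Gal's conjecture for arbitrary flag spheres. We also leave open whether the conjecture of Nevo and Petersen holds for all simplicial arrangements, and which sequences of edge subdivisions produce $\gv$-vector fans.

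\section{Preliminaries}\label{sec_prelim}

\subsection{Fans}
Let $V$ be a real vector space of dimension $n$. A \textbf{cone} is an intersection of finitely many closed linear half-spaces. Cones may contain lines, and $V$ itself is a cone. A \textbf{fan} is a nonempty finite set of cones, closed under taking faces, any two of which meet in a common face. A fan whose union is a cone $C$ is a \textbf{subdivision} of $C$. The trivial subdivision, consisting of the faces of $C$, is denoted $\langle C\rangle$. A fan is \textbf{complete} if it subdivides $V$, \textbf{pointed} if it contains the cone $0$, and \textbf{simplicial} if each of its cones is generated by linearly independent vectors. We regard a complete simplicial fan as a simplicial sphere on its set of rays. For a fan $\Sigma$ and a cone $K$, we put $\Sigma|_K:=\{\sigma\in\Sigma:\sigma\subseteq K\}$.

A fan $\Sigma$ \textbf{refines} a fan $\Delta$ if they have the same union and each cone of $\Sigma$ lies in a cone of $\Delta$. The smallest cone $\pi(\sigma)\in\Delta$ containing $\sigma\in\Sigma$ is the \textbf{carrier} of $\sigma$, and we denote the refinement by $\pi:\Sigma\to\Delta$. The carrier is the unique cone of $\Delta$ whose relative interior contains that of $\sigma$. Consequently carrier maps compose, and $\Sigma|_\delta$ is a subdivision of $\delta$ for every $\delta\in\Delta$.

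Let $\Delta$ be a simplicial fan with a chosen generator on each ray. Two generators $x,y$ are \textbf{adjacent} if they generate a two-dimensional cone of $\Delta$. The \textbf{edge subdivision} of $\Delta$ at $\{x,y\}$ replaces each cone containing $x$ and $y$ by the two cones obtained by substituting $x+y$ for $x$ or for $y$, together with their faces. If $\Delta$ is the normal fan of a simple polytope, the new fan is the normal fan of the polytope obtained by cutting off a face of codimension two. The \textbf{orthant fan} of $\Rbb^n$, formed by the coordinate orthants and their faces, is the normal fan of a cube.

\subsection{$h$-polynomials and $\gamma$-polynomials}
Let $\tau$ be a face of a cone $\rho$, and write $r(\tau,\rho):=\dim\rho-\dim\tau$. The faces between $\tau$ and $\rho$ form the face lattice of a polytope. Its \textbf{toric $g$-polynomial} $g_{\tau\rho}\in\Zbb[t]$ \cite{stanley87} is determined by $g_{\rho\rho}=1$, by $\deg g_{\tau\rho}<r(\tau,\rho)/2$ for $\tau\ne\rho$, and by
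\begin{equation}\label{eq_g}
t^{r(\tau,\rho)}g_{\tau\rho}(t^{-1})=\sum_{\tau\subseteq\sigma\subseteq\rho}g_{\tau\sigma}(t)\,(t-1)^{r(\sigma,\rho)},
\end{equation}
where $\sigma$ runs over faces of $\rho$. It depends only on the poset $[\tau,\rho]$, and it equals $1$ if $\rho$ is simplicial. The following theorem is due to Stanley for rational polytopes and to Karu in general.

\begin{theorem}\cite{stanley87,karu04}\label{thm_karu}
The toric $g$-polynomial of a convex polytope has nonnegative coefficients.
\end{theorem}

The \textbf{$h$-polynomial} of a complete pointed fan $\Sigma$ is
$$h_\Sigma(t):=\sum_{\sigma\in\Sigma}g_{0\sigma}(t)\,(t-1)^{n-\dim\sigma}.$$
If $\Sigma$ is simplicial, this is the usual $h$-polynomial of a simplicial sphere. One always has $t^nh_\Sigma(t^{-1})=h_\Sigma(t)$ \cite{stanley87}, so there are unique integers $\gamma_i$ with $h_\Sigma(t)=\sum_{i\le n/2}\gamma_it^i(1+t)^{n-2i}$. The \textbf{$\gamma$-polynomial} is $\gamma_\Sigma(z):=\sum_i\gamma_iz^i$. Inequalities between polynomials are understood coefficientwise, and $\Sigma$ is \textbf{$\gamma$-positive} if $\gamma_\Sigma\ge0$.

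\subsection{Presentations and $\gv$-vector fans}
Let $\Lambda$ be a finite dimensional algebra over a field $\Bbbk$ with $n$ simple modules. All modules are finite dimensional. The classes of the indecomposable projective modules identify the Grothendieck group of projectives with $\Zbb^n$.

A \textbf{presentation} $Z$ is a homomorphism $f_Z:Z^{-1}\to Z^0$ between projective modules \cite{df}. Its \textbf{$\gv$-vector} is $\gv(Z):=[Z^0]-[Z^{-1}]\in\Zbb^n$. Given presentations $Z$ and $Z'$, set
\begin{align*}
\Hom^0(Z,Z')&:=\Hom_\Lambda(Z^{-1},Z'^{-1})\oplus\Hom_\Lambda(Z^0,Z'^0),\\
\Hom^1(Z,Z')&:=\Hom_\Lambda(Z^{-1},Z'^0).
\end{align*}
We compose these as graded maps, and we define
$$d:\Hom^0(Z,Z')\longrightarrow\Hom^1(Z,Z'),\qquad du:=f_{Z'}u-uf_Z.$$
Then $d(uu')=(du)u'+u(du')$. The morphisms of presentations are the elements of $\ker d$. We say $Z$ is \textbf{rigid} if $d$ is surjective for the pair $(Z,Z)$, and that $Z$ and $Z'$ are \textbf{compatible} if $Z\oplus Z'$ is rigid. Let $\rig(\Lambda)$ be the set of isomorphism classes of indecomposable rigid presentations $Z$ for which $f_Z$ is not an isomorphism. These are the indecomposable two-term presilting complexes of \cite{air}.

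\subsection{Torsion classes}
A \textbf{torsion class} is a class $\Tcal$ of modules that contains $0$ and is closed under quotients and extensions. We write $\Tcal^\perp$ for the class of modules $M$ with $\Hom_\Lambda(\Tcal,M)=0$. Every module has a submodule in $\Tcal$ with quotient in $\Tcal^\perp$. A \textbf{brick} is a module whose endomorphism ring is a division ring, and a \textbf{semibrick} is a set of isomorphism classes of bricks with no nonzero homomorphisms between distinct members. The algebra $\Lambda$ is $\tau$-tilting finite if and only if it has finitely many bricks up to isomorphism \cite{dij}. In particular, this property passes to quotient algebras.

\begin{theorem}\cite{air,dij}\label{thm_gfan}
Let $\Lambda$ be $\tau$-tilting finite.
\begin{itemize}
\item[a)] The set $\rig(\Lambda)$ is finite. The cones generated by the $\gv$-vectors of its pairwise compatible subsets form a complete simplicial fan $\Sigma(\Lambda)$ in $\Rbb^n$, with one ray for each element of $\rig(\Lambda)$. The $\gv$-vectors generating a maximal cone form a basis of $\Zbb^n$.
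\item[b)] If $U$ is a rigid direct sum of elements of $\rig(\Lambda)$, then $U^{-1}$ and $U^0$ have no nonzero direct summand in common.
\item[c)] The maximal cones of $\Sigma(\Lambda)$ are in bijection with $\tors(\Lambda)$, and two of them share a facet exactly when one of the torsion classes covers the other. Let $\Tcal$ correspond to the cone of $U=U_1\oplus\cdots\oplus U_n$. Then a module $M$ lies in $\Tcal$ (resp., $\Tcal^\perp$) if and only if the map $\Hom_\Lambda(U^0,M)\to\Hom_\Lambda(U^{-1},M)$ is surjective (resp., injective).
\end{itemize}
\end{theorem}

We abbreviate $h_{\Sigma(\Lambda)}$ and $\gamma_{\Sigma(\Lambda)}$ to $h_\Lambda$ and $\gamma_\Lambda$.

\begin{proposition}\cite{asai,ahikm1}\label{prop_h}
If $\Lambda$ is $\tau$-tilting finite, then the coefficient of $t^i$ in $h_\Lambda$ is the number of torsion classes with exactly $i$ lower covers. It is also the number of semibricks of cardinality $i$.
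\end{proposition}

Thus $h_\Lambda(1)=|\tors(\Lambda)|$. If $\Lambda$ has $b$ bricks, then $\gamma_1=b-n$ and $\Sigma(\Lambda)$ has $b+n$ rays. Both $h_\Lambda$ and $\gamma_\Lambda$ are multiplicative under direct products of algebras. If $\Lambda$ is semisimple, then $\Sigma(\Lambda)$ is the orthant fan and $\gamma_\Lambda=1$.

\section{Edge subdivisions of $\gv$-vector fans}\label{sec_subdivision}

In this section and the next, $\Bbbk$ is algebraically closed and $\Lambda$ is $\tau$-tilting finite. For an ideal $I\subseteq\rad\Lambda$, we identify the Grothendieck groups of projectives of $\Lambda$ and $\Lambda/I$ by $[P]\mapsto[P/IP]$.

We pass from $\Sigma(\Lambda/I)$ to $\Sigma(\Lambda)$ through fans that need not be $\gv$-vector fans. Each ray carries a presentation whose map has been put in general position only up to a subspace $\Ncal$, and we shrink this subspace step by step.

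\begin{definition}\label{def_reduction}
Consider a triple $(\Zcal,\Delta,\Ncal)$ consisting of a finite set $\Zcal$ of presentations, a complete simplicial fan $\Delta$ with one ray for each $Z\in\Zcal$, generated by $\gv(Z)$, and a subspace $\Ncal(Z,Z')\subseteq\Hom^1(Z,Z')$ for all $Z,Z'\in\Zcal$. Put
$$\Ccal(Z,Z'):=\{u\in\Hom^0(Z,Z'):\ du\in\Ncal(Z,Z')\},$$
and extend $\Ncal$ and $\Ccal$ to direct sums of members of $\Zcal$ by taking matrices. The triple is a \textbf{partial reduction} if the following conditions hold.
\begin{itemize}
\item[(R1)] Composing an element of $\Ncal$ with an element of $\Ccal$, on either side, gives an element of $\Ncal$. (By the product rule for $d$, it follows that $\Ccal$ is a category.)
\item[(R2)] The algebra $\Ccal(Z,Z)$ is local for every $Z\in\Zcal$.
\item[(R3)] If $Z,Z'\in\Zcal$ are equal, or adjacent in $\Delta$, then $\Hom^1(Z,Z')=\Ncal(Z,Z')+\im d$.
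\item[(R4)] Let $Z,Z'$ be direct sums of members of $\Zcal$, let $x\in\Ncal(Z,Z)$ and $x'\in\Ncal(Z',Z')$, and let $u\in\Hom^0(Z,Z')$. If $(f_{Z'}+x')u-u(f_Z+x)\in\Ncal(Z,Z')$, then $u\in\Ccal(Z,Z')$.
\end{itemize}
We write $\dim\Ncal:=\sum_{Z,Z'\in\Zcal}\dim_\Bbbk\Ncal(Z,Z')$.
\end{definition}

\begin{theorem}\label{thm_subdivision}
Let $\Lambda$ be a $\tau$-tilting finite algebra over an algebraically closed field, and let $I\subseteq\rad\Lambda$ be an ideal. Then $\Sigma(\Lambda)$ is obtained from $\Sigma(\Lambda/I)$ by a finite sequence of edge subdivisions. In particular, $\Sigma(\Lambda)$ is obtained in this way from the orthant fan.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem_start}, there is a partial reduction whose fan is $\Sigma(\Lambda/I)$. As long as $\Ncal\ne0$, Lemma~\ref{lem_step} produces a new partial reduction in one of two ways. Either $\Zcal$ and $\Delta$ are unchanged and $\dim\Ncal$ drops, or $\Delta$ undergoes an edge subdivision. By Lemma~\ref{lem_generic}, every ray of every fan that we meet is a ray of $\Sigma(\Lambda)$. So there are only finitely many steps of the second kind, and the process reaches a partial reduction $(\Zcal,\Delta,0)$.

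For this partial reduction, Lemma~\ref{lem_generic} shows that the members of $\Zcal$ belong to $\rig(\Lambda)$, and (R3) shows that adjacent members are compatible. Hence every cone of $\Delta$ is a cone of $\Sigma(\Lambda)$. Since $\Delta$ is complete, $\Delta=\Sigma(\Lambda)$. The last assertion is the case $I=\rad\Lambda$.
\end{proof}

In toric terms, the morphism of varieties defined by $\Sigma(\Lambda)\to\Sigma(\Lambda/I)$ is a composite of blow-ups along smooth invariant centers of codimension two. Counting rays gives the following polytopal form of the theorem.

\begin{corollary}\label{cor_cube}
If $\Lambda$ has $n$ simple modules and $b$ bricks, then the Hasse diagram of $\tors(\Lambda)$ is the graph of a simple polytope obtained from the $n$-cube by successively cutting off $b-n$ faces of codimension two.
\end{corollary}

We now turn to the conjectures of Gal and of Nevo and Petersen. Recall that the link of a cone of $\Sigma(\Lambda)$ is isomorphic to the sphere $\Sigma(\Gamma)$ of another algebra $\Gamma$, called a \textbf{$\tau$-tilting reduction} of $\Lambda$ \cite{jasso,ahikm1}. The \textbf{clique polynomial} of a graph is $\sum z^{|S|}$, summed over all sets $S$ of pairwise adjacent vertices.

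\begin{corollary}\label{cor_clique}
There is a graph $G$ with $b-n$ vertices whose clique polynomial is $\gamma_\Lambda$. For every $\tau$-tilting reduction $\Gamma$ of $\Lambda$, the polynomial $\gamma_\Gamma$ is the clique polynomial of an induced subgraph of $G$. In particular, $\gamma_\Lambda\ge\gamma_\Gamma\ge0$.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm_subdivision} with Lemma~\ref{lem_av}.
\end{proof}

\begin{corollary}\label{cor_bounds}
Suppose $\Lambda$ has $n\ge2$ simple modules and $b$ bricks, and put $m=\lfloor n/2\rfloor$. Then
$$2^{n-2}(4+b-n)\ \le\ |\tors(\Lambda)|\ \le\ 2^{n-2m}\left(4+\frac{b-n}{m}\right)^m.$$
The lower bound is attained for all $b\ge n$, and the upper bound is attained whenever $m$ divides $b-n$.
\end{corollary}

\begin{proof}
Put $s=b-n$. We have $|\tors(\Lambda)|=\sum_i\gamma_i2^{n-2i}$ with $\gamma_0=1$ and $\gamma_1=s$, so the lower bound follows from $\gamma_\Lambda\ge0$. The graph $G$ of Corollary~\ref{cor_clique} has $s$ vertices and no clique of size $m+1$. By Zykov's theorem \cite{zykov}, such a graph has at most $\binom mi(s/m)^i$ cliques of size $i$. Summing over $i$ gives the upper bound.

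Every fan obtained from the orthant fan of $\Rbb^2$ by edge subdivisions is a $\gv$-vector fan \cite{ahikm2}. So for each $j\ge0$ there is an algebra $\Lambda_j$ with two simple modules and $\gamma_{\Lambda_j}=1+jz$. The two bounds are attained by $\Lambda_s\times\Bbbk^{n-2}$ and $(\Lambda_{s/m})^m\times\Bbbk^{n-2m}$.
\end{proof}

\begin{example}
Let $\Lambda$ be the cluster-tilted algebra of the oriented 3-cycle, which is the running example of \cite{gm}. It has six bricks. With the vertices suitably numbered modulo $3$, the rays of $\Sigma(\Lambda)$ are generated by the vectors $\pm[P_i]$ and by the $\gv$-vectors $[P_i]-[P_{i+1}]$ of the three simple modules. The oriented exchange graph is therefore the graph of a cube with three pairwise disjoint edges cut off. Here $G$ consists of three isolated vertices, and
$$h_\Lambda(t)=(1+t)^3+3t(1+t)=1+6t+6t^2+t^3$$
accounts for the $14$ torsion classes.
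\end{example}

\begin{example}
Let $Q$ be a Dynkin quiver with Weyl group $W$. The path algebra $\Bbbk Q$ is a quotient of the preprojective algebra by an ideal contained in the radical, and the $\gv$-vector fan of the preprojective algebra is the Coxeter fan \cite{mizuno}. So the $W$-permutohedron is, up to normal equivalence, obtained from the generalized associahedron of $Q$ by cutting off faces of codimension two. That the generalized associahedron is itself a 2-truncated cube was proved by Gorsky \cite{gorsky}.
\end{example}

\section{Properties of partial reductions}\label{sec_reductions}

Here we prove the three lemmas used for Theorem~\ref{thm_subdivision}.

\begin{lemma}\label{lem_start}
For every ideal $I\subseteq\rad\Lambda$, there is a partial reduction whose fan is $\Sigma(\Lambda/I)$.
\end{lemma}

\begin{proof}
Homomorphisms between projective $\Lambda/I$-modules lift to their projective covers over $\Lambda$. Let $\Zcal$ contain one lift of each element of $\rig(\Lambda/I)$, and put $\Ncal(Z,Z'):=\Hom_\Lambda(Z^{-1},IZ'^0)$. These subspaces are stable under composition with all of $\Hom^0$, which gives (R1) and (R4). The space $\Ccal(Z,Z')$ consists of the maps that become morphisms of presentations modulo $I$. So $\Ccal(Z,Z)$ surjects, with nilpotent kernel, onto the endomorphism algebra of an indecomposable presentation over $\Lambda/I$. This gives (R2). Finally, (R3) says that equal or adjacent elements of $\rig(\Lambda/I)$ are compatible.
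\end{proof}

\begin{lemma}\label{lem_generic}
Let $(\Zcal,\Delta,\Ncal)$ be a partial reduction, and let $Z\in\Zcal$. The elements $x\in\Ncal(Z,Z)$ for which $f_Z+x$ is rigid form a nonempty Zariski open set. The corresponding presentations are isomorphic to each other and belong to $\rig(\Lambda)$. In particular, $\gv(Z)$ generates a ray of $\Sigma(\Lambda)$.
\end{lemma}

\begin{proof}
The group $\mathsf{G}=\Aut(Z^{-1})\times\Aut(Z^0)$ is open in $\Hom^0(Z,Z)$ and acts on $\Hom^1(Z,Z)$ by conjugation. The stabilizer of a map $f$ is open in the kernel of $u\mapsto fu-uf$. By counting dimensions, $f$ is rigid if and only if its orbit is open. An affine space contains at most one open orbit.

We check that an open orbit exists. By Theorem~\ref{thm_gfan} a), there is a rigid direct sum $U$ of elements of $\rig(\Lambda)$ with $\gv(U)=\gv(Z)$. By part b), there is a projective module $P$ with $Z^{-1}\cong U^{-1}\oplus P$ and $Z^0\cong U^0\oplus P$. The map $f_U\oplus1_P$ is rigid.

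Now consider the morphism of smooth varieties
$$\mathsf{G}\times\Ncal(Z,Z)\longrightarrow\Hom^1(Z,Z),\qquad(u,x)\longmapsto u(f_Z+x)u^{-1}.$$
Its differential at $(1,0)$ is $(u,x)\mapsto x-du$, which is surjective by (R3). So the morphism is dominant, and its image meets the open orbit. Therefore $f_Z+\Ncal(Z,Z)$ meets the open orbit in a nonempty open set.

By (R4), the endomorphism algebra of $f_Z+x$ is a subalgebra of $\Ccal(Z,Z)$. A unital subalgebra of a finite dimensional local algebra is local, so $f_Z+x$ is indecomposable. It is not an isomorphism, since $\gv(Z)\ne0$.
\end{proof}

The two alternatives in the next lemma are modeled on the regularization and edge reduction steps of \cite{drozd,cb}.

\begin{lemma}\label{lem_step}
Let $(\Zcal,\Delta,\Ncal)$ be a partial reduction with $\Ncal\ne0$. Then there is either
\begin{itemize}
\item[a)] a partial reduction $(\Zcal,\Delta,\Ncal')$ with $\dim\Ncal'<\dim\Ncal$, or
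\item[b)] a partial reduction $(\Zcal^+,\Delta^+,\Ncal^+)$ in which $\Delta^+$ is an edge subdivision of $\Delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $A=\bigoplus_{Z,Z'\in\Zcal}\Ccal(Z,Z')$. Distinct members of $\Zcal$ have distinct $\gv$-vectors, so they are not isomorphic in $\Ccal$. Since $\Bbbk$ is algebraically closed, (R2) gives $A/\rad A\cong\Bbbk^{\Zcal}$. For $u\in A$, we write $c_Z(u)$ for the coordinate at $Z$ of its class. By (R1), $\bigoplus\Ncal(Z,Z')$ is an $A$-bimodule. Choose a maximal proper sub-bimodule $\Ncal'$. The quotient is annihilated by $\rad A$ on both sides, so it is one-dimensional. It is spanned by the class of some $\xi\in\Ncal(X,Y)$ with $X,Y\in\Zcal$, and
\begin{equation}\label{eq_top}
\xi u\equiv c_X(u)\,\xi\quad\text{and}\quad u\xi\equiv c_Y(u)\,\xi\pmod{\Ncal'}\qquad\text{for all }u\in A.
\end{equation}

\emph{Step 1: shrinking $\Ncal$.} Let $\Ccal'=d^{-1}(\Ncal')$, so that $\Ccal'\subseteq\Ccal$. The triple $(\Zcal,\Delta,\Ncal')$ satisfies (R1) because $\Ncal'$ is a sub-bimodule. It satisfies (R2) because $\Ccal'(Z,Z)$ is a unital subalgebra of $\Ccal(Z,Z)$. For (R4), suppose that $x$, $x'$, and $(f_{Z'}+x')u-u(f_Z+x)$ lie in $\Ncal'$. Then $u\in\Ccal$ by (R4) for $\Ncal$. So $x'u-ux\in\Ncal'$, and hence $du\in\Ncal'$.

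Condition (R3) can fail only for the pair $(X,Y)$. If it does not fail, then a) holds. So we assume from now on that $X$ and $Y$ are equal or adjacent and that $\xi\notin\Ncal'(X,Y)+\im d$. An element of $\im d$ that lies in $\Ncal$ must then lie in $\Ncal'$. In other words,
\begin{equation}\label{eq_closed}
du\in\Ncal'\qquad\text{for all }u\in\Ccal.
\end{equation}

\emph{Step 2: $X\ne Y$.} Suppose $X=Y$. The open set of Lemma~\ref{lem_generic} is not contained in an affine hyperplane. So it contains elements $x\equiv\lambda\xi$ and $x'\equiv\lambda'\xi\pmod{\Ncal'}$ with $\lambda\ne\lambda'$, and there is an invertible $u\in\Hom^0(X,X)$ with $(f_X+x')u=u(f_X+x)$. By (R4) we have $u\in\Ccal(X,X)$, and $c_X(u)\ne0$ since $u$ is not nilpotent. By \eqref{eq_top},
$$du=ux-x'u\equiv c_X(u)(\lambda-\lambda')\,\xi\not\equiv0\pmod{\Ncal'},$$
which contradicts \eqref{eq_closed}. Thus $X$ and $Y$ are adjacent.

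\emph{Step 3: the new triple.} Define a presentation $W$ by
$$W^{-1}=X^{-1}\oplus Y^{-1},\qquad W^0=X^0\oplus Y^0,\qquad f_W=\begin{pmatrix}f_X&0\\ \xi&f_Y\end{pmatrix}.$$
Then $\gv(W)=\gv(X)+\gv(Y)$. Let $\Zcal^+=\Zcal\cup\{W\}$, and let $\Delta^+$ be the edge subdivision of $\Delta$ at $\{\gv(X),\gv(Y)\}$. If $Z$ is a direct sum of members of $\Zcal^+$, let $\ov Z$ be the result of replacing every summand $W$ by $X\oplus Y$. Then $Z$ and $\ov Z$ have the same terms, and $f_Z=f_{\ov Z}+\xi_Z$ with $\xi_Z\in\Ncal(\ov Z,\ov Z)$. Put
$$\Ncal^+(Z,Z'):=\Ncal'(\ov Z,\ov{Z'}).$$
We write $d$ and $\bar d$ for the differentials of the pairs $(Z,Z')$ and $(\ov Z,\ov{Z'})$, so that $du=\bar du+\xi_{Z'}u-u\xi_Z$. Conditions (R4) and (R1) for $\Ncal$ give the two implications in
\begin{equation}\label{eq_kernel}
du\in\Ncal(\ov Z,\ov{Z'})\quad\Longleftrightarrow\quad u\in\Ccal(\ov Z,\ov{Z'}).
\end{equation}
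In particular, $\Ccal^+(Z,Z'):=d^{-1}(\Ncal^+(Z,Z'))$ is contained in $\Ccal(\ov Z,\ov{Z'})$.

\emph{Step 4: verifying the conditions.} Condition (R1) follows from the last inclusion, since $\Ncal'$ is a sub-bimodule.

For (R4), suppose that $x$, $x'$, and $(f_{Z'}+x')u-u(f_Z+x)$ lie in $\Ncal^+$. Applying (R4) for $\Ncal$ to the elements $\xi_Z+x$ and $\xi_{Z'}+x'$, we get $u\in\Ccal(\ov Z,\ov{Z'})$. So $x'u-ux\in\Ncal^+$, and hence $du\in\Ncal^+$.

Condition (R2) holds for the members of $\Zcal$ by Step 1. If $u\in\Ccal(X\oplus Y,X\oplus Y)$, then \eqref{eq_top} and \eqref{eq_closed} give
$$f_Wu-uf_W=\bar du+\xi u-u\xi\equiv(c_X(u)-c_Y(u))\,\xi\pmod{\Ncal'}.$$
So $\Ccal^+(W,W)$ is the subalgebra of $\Ccal(X\oplus Y,X\oplus Y)$ defined by $c_X=c_Y$. Each of its elements is a scalar plus an element of $\rad A$, so it is local.

For (R3), let $Z,Z'\in\Zcal^+$ be equal or adjacent in $\Delta^+$. Every summand of $\ov Z$ is then equal or adjacent in $\Delta$ to every summand of $\ov{Z'}$. Consider the two linear maps
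$$\Hom^0(Z,Z')\longrightarrow\Hom^1(Z,Z')/\Ncal(\ov Z,\ov{Z'})$$
induced by $\bar d$ and by $d$. The first is surjective by (R3) for $\Ncal$. By \eqref{eq_kernel} they have the same kernel, so the second is surjective too. It remains to show that $\Ncal(\ov Z,\ov{Z'})\subseteq\Ncal'(\ov Z,\ov{Z'})+\im d$. This is clear unless $X$ is a summand of $\ov Z$ and $Y$ is a summand of $\ov{Z'}$, in which case it suffices to show that $\xi\in\im d$. As $X$ and $Y$ are not adjacent in $\Delta^+$, the pair $(Z,Z')$ is one of $(X,W)$, $(W,W)$, and $(W,Y)$. In the first two cases, let $u$ be the identity on $X$ and zero elsewhere. Then $du=\xi$. In the third case, let $u$ be the projection onto $Y$. Then $du=-\xi$. Hence b) holds.
\end{proof}

\section{Guillotine fans}\label{sec_guillotine}

A linear hyperplane $H\subseteq V$ \textbf{cuts} a cone $C$ if $C$ has points strictly on both sides of $H$. In that case we write $C_+$ and $C_-$ for the intersections of $C$ with the two closed half-spaces, and we put $C_0:=C\cap H$. The \textbf{split} of $C$ along $H$ is the fan $\langle C_+\rangle\cup\langle C_-\rangle$. A subdivision of $C$ none of whose cones is cut by $H$ refines the split.

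\begin{definition}\label{def_guillotine}
A subdivision $\Sigma$ of a cone $C$ is \textbf{guillotine} if either
\begin{itemize}
\item[i)] $\Sigma=\langle C\rangle$, or
\item[ii)] there is a hyperplane that cuts $C$ but cuts no cone of $\Sigma$, and for which the subdivisions $\Sigma|_{C_+}$ of $C_+$ and $\Sigma|_{C_-}$ of $C_-$ are guillotine.
\end{itemize}
A \textbf{guillotine fan} is a pointed guillotine subdivision of $V$.
\end{definition}

The definition is recursive in the number of cones. A simplicial guillotine fan is flag, because a set of pairwise adjacent rays lies weakly on one side of each successive cut.

\begin{theorem}\label{thm_guillotine}
Every guillotine fan is $\gamma$-positive. Moreover, if $\Sigma$ and $\Delta$ are guillotine fans and $\Sigma$ refines $\Delta$, then $\gamma_\Sigma\ge\gamma_\Delta$.
\end{theorem}

The proof occupies the rest of the section. We first state the consequence for arrangements. A finite arrangement of linear hyperplanes in $V$ is \textbf{essential} if the hyperplanes intersect in $0$. Its closed regions and their faces then form a complete pointed fan.

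\begin{corollary}\label{cor_arrangement}
The fan of an essential real hyperplane arrangement is $\gamma$-positive, and its $\gamma$-polynomial does not decrease when a hyperplane is added. In particular, Gal's conjecture holds for every simplicial hyperplane arrangement.
\end{corollary}

\begin{proof}
Let $\Sigma$ be the fan, and let $C$ be a closed region of a subarrangement. If no hyperplane of the arrangement cuts $C$, then $\Sigma|_C=\langle C\rangle$. Otherwise some hyperplane cuts $C$ into two closed regions of a larger subarrangement, and it cuts no cone of $\Sigma$. By induction on the number of regions in $C$, the subdivision $\Sigma|_C$ is guillotine. Take $C=V$ and apply Theorem~\ref{thm_guillotine}.
\end{proof}

For reflection arrangements, this reproves the $\gamma$-positivity of the Eulerian polynomials of finite Coxeter groups \cite{stembridge} without the classification.

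\subsection{Pushing forward along a refinement}
We use a version of the formalism of local $h$-polynomials due to Stanley \cite{stanley92} and to Katz and Stapledon \cite{ks}, normalized as in Kazhdan--Lusztig theory. Let $v$ be an indeterminate, and put
$$\alpha:=v-v^{-1},\qquad\beta:=v+v^{-1}.$$
For cones $\tau\subseteq\sigma$ of a fan, define $p_{\tau\sigma}:=v^{-r(\tau,\sigma)}g_{\tau\sigma}(v^2)$, and set $p_{\tau\sigma}:=0$ if $\tau\not\subseteq\sigma$. Then $p_{\sigma\sigma}=1$, and $p_{\tau\sigma}\in v^{-1}\Zbb[v^{-1}]$ for $\tau\ne\sigma$. Let $\mu(\tau,\sigma)$ be the coefficient of $v^{-1}$ in $p_{\tau\sigma}$. By Theorem~\ref{thm_karu},
\begin{equation}\label{eq_mu}
\mu(\tau,\sigma)\ge0.
\end{equation}

For a fan $\Sigma$, let $M(\Sigma)$ be the free $\Zbb[v,v^{-1}]$-module with basis $\{e_\sigma\}_{\sigma\in\Sigma}$. By triangularity, the elements
$$B_\tau:=\sum_{\sigma\in\Sigma}p_{\tau\sigma}\,e_\sigma\qquad(\tau\in\Sigma)$$
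form a second basis. Let $M^+(\Sigma)$ be the set of linear combinations of the $B_\tau$ with coefficients in $\Nbb[\beta]$, the polynomials in $\beta$ with nonnegative integer coefficients. A refinement $\pi:\Sigma\to\Delta$ induces a linear map
$$\pi_*:M(\Sigma)\longrightarrow M(\Delta),\qquad\pi_*e_\sigma:=\alpha^{\dim\pi(\sigma)-\dim\sigma}\,e_{\pi(\sigma)},$$
and these maps are compatible with composition. We call $\pi$ \textbf{positive} if $\pi_*$ maps $M^+(\Sigma)$ into $M^+(\Delta)$. A composite of positive refinements is positive.

\begin{lemma}\label{lem_local}
Let $\pi:\Sigma\to\Delta$ be a refinement. If $\Sigma|_\delta\to\langle\delta\rangle$ is positive for every $\delta\in\Delta$, then $\pi$ is positive.
\end{lemma}

\begin{proof}
Fix $\delta\in\Delta$. Consider the projections $M(\Sigma)\to M(\Sigma|_\delta)$ and $M(\Delta)\to M(\langle\delta\rangle)$ that send $e_\sigma$ to $0$ when $\sigma\not\subseteq\delta$. They send $B_\sigma$ to $B_\sigma$ if $\sigma\subseteq\delta$, and to $0$ otherwise. They commute with $\pi_*$, because $\sigma\subseteq\delta$ if and only if $\pi(\sigma)\subseteq\delta$. So the coefficient of $B_\delta$ in $\pi_*B_\tau$ is $0$ if $\tau\not\subseteq\delta$, and otherwise it equals the same coefficient computed for $\Sigma|_\delta\to\langle\delta\rangle$. In both cases it lies in $\Nbb[\beta]$.
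\end{proof}

Define an additive map $D:M(\Sigma)\to M(\Sigma)$ by
$$D\bigl(a(v)\,e_\sigma\bigr):=a(v^{-1})\sum_{\rho\supseteq\sigma}(-\alpha)^{r(\sigma,\rho)}\,e_\rho.$$

\begin{lemma}\label{lem_selfdual}
We have $DB_\tau=B_\tau$ for all $\tau\in\Sigma$. Conversely, suppose that $y=\sum a_\sigma e_\sigma$ satisfies $Dy=y$ and that all $a_\sigma$ lie in $\Zbb[v^{-1}]$. Then $y=\sum a^0_\sigma B_\sigma$, where $a^0_\sigma$ is the constant term of $a_\sigma$.
\end{lemma}

\begin{proof}
Put $t=v^{-2}$ in \eqref{eq_g} and multiply by $v^{r(\tau,\rho)}$. This gives
$$p_{\tau\rho}(v)=\sum_{\tau\subseteq\sigma\subseteq\rho}p_{\tau\sigma}(v^{-1})(-\alpha)^{r(\sigma,\rho)},$$
which is the first assertion. Therefore $y'=y-\sum a^0_\sigma B_\sigma$ is fixed by $D$, and its coefficients lie in $v^{-1}\Zbb[v^{-1}]$. If $y'\ne0$, choose a minimal cone at which its coefficient $a$ is nonzero. Comparing coefficients in $Dy'=y'$ gives $a(v^{-1})=a(v)$, which is impossible.
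\end{proof}

\subsection{A single cut}
Let $H$ cut the cone $C$, let $\Delta$ be the split of $C$ along $H$, and let $\pi:\Delta\to\langle C\rangle$ be the refinement. The faces of $C_+$ and $C_-$ are the intersections of faces of $C$ with $H$ or with one of its half-spaces. So the fibers of $\pi$ are as follows. If $H$ does not cut the face $F$ of $C$, then $\pi^{-1}(F)=\{F\}$. If $H$ cuts $F$, then $\pi^{-1}(F)=\{F_+,F_-,F_0\}$, where $\dim F_\pm=\dim F$ and $\dim F_0=\dim F-1$.

\begin{lemma}\label{lem_commute}
We have $\pi_*D=D\pi_*$.
\end{lemma}

\begin{proof}
It suffices to compare the two sides on $e_\sigma$ for $\sigma\in\Delta$. With $F$ running over the faces of $C$ that contain $\sigma$, the definitions give
$$D\pi_*e_\sigma=\sum_F(-\alpha)^{\dim F-\dim\sigma}e_F,\qquad\pi_*De_\sigma=\sum_F\varepsilon_F\,(-\alpha)^{\dim F-\dim\sigma}e_F.$$
Here $\varepsilon_F$ is the sum of $(-1)^{\dim F-\dim\rho}$ over the cones $\rho\in\pi^{-1}(F)$ containing $\sigma$. If $F$ is not cut, then $\varepsilon_F=1$. If $F$ is cut and $\sigma\subseteq H$, then $\varepsilon_F=1+1-1=1$. If $F$ is cut and $\sigma\not\subseteq H$, then $\sigma$ lies in exactly one of $F_+$ and $F_-$, and again $\varepsilon_F=1$.
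\end{proof}

\begin{proposition}\label{prop_cut}
Let $\tau\in\Delta$.
\begin{itemize}
\item[a)] If $\tau=G_0$ for a face $G$ of $C$ that is cut by $H$, then $\pi_*B_\tau=\beta B_G$.
\item[b)] Otherwise $\pi_*B_\tau=B_{\pi(\tau)}+\sum_F\mu(\tau,F_0)\,B_F$, summed over the faces $F$ of $C$ that are cut by $H$.
\end{itemize}
In particular, $\pi$ is positive.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem_selfdual} and \ref{lem_commute}, the element $\pi_*B_\tau$ is fixed by $D$. Its coefficient at $e_F$ is
\begin{equation}\label{eq_coefficient}
\begin{cases}p_{\tau F}&\text{if $F$ is not cut,}\\ p_{\tau F_+}+p_{\tau F_-}+\alpha\,p_{\tau F_0}&\text{if $F$ is cut.}\end{cases}
\end{equation}

a) A face $F$ contains $\tau$ if and only if it contains $G=\pi(\tau)$, and every such face is cut. For such $F$, the map $F'\mapsto F'_0$ is an isomorphism of posets $[G,F]\to[\tau,F_0]$ with inverse $\pi$. So $p_{\tau F_0}=p_{GF}$. The element $\pi_*B_\tau-\beta B_G$ is fixed by $D$, and its coefficient at $e_F$ is
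$$p_{\tau F_+}+p_{\tau F_-}-2v^{-1}p_{GF}\ \in\ v^{-1}\Zbb[v^{-1}].$$
Its coefficients at the other faces are $0$. By Lemma~\ref{lem_selfdual}, it vanishes.

b) For each cut face $F$ we have $\tau\ne F_0$. So $\alpha\,p_{\tau F_0}$ lies in $\Zbb[v^{-1}]$ and has constant term $\mu(\tau,F_0)$. The remaining terms in \eqref{eq_coefficient} lie in $v^{-1}\Zbb[v^{-1}]$, except for the single term $p_{\tau\tau}=1$, which occurs for $F=\pi(\tau)$. The formula now follows from Lemma~\ref{lem_selfdual}.

The last assertion follows from a), b), and \eqref{eq_mu}.
\end{proof}

\begin{remark}
The two cases of Proposition~\ref{prop_cut} have the same shape as the rule for multiplying a Kazhdan--Lusztig basis element by that of a simple reflection \cite{kl}. For rational cones the geometric reason is also the same: a split defines a proper morphism whose fibers have dimension at most one.
\end{remark}

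\subsection{Proof of the theorem}

\begin{proposition}\label{prop_positive}
If $\Sigma$ is a guillotine subdivision of a cone $C$, then $\Sigma\to\langle C\rangle$ is positive.
\end{proposition}

\begin{proof}
We use induction on the number of cones of $\Sigma$. If $\Sigma=\langle C\rangle$, there is nothing to prove. Otherwise let $\Delta$ be the split of $C$ along a hyperplane as in Definition~\ref{def_guillotine} ii). For $\delta\in\Delta$, the subdivision $\Sigma|_\delta$ is guillotine by Lemma~\ref{lem_restrict}. It has fewer cones than $\Sigma$, since $\delta\ne C$. By induction and Lemma~\ref{lem_local}, the refinement $\Sigma\to\Delta$ is positive. The refinement $\Delta\to\langle C\rangle$ is positive by Proposition~\ref{prop_cut}, and hence so is the composite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_guillotine}]
The fan $\langle V\rangle$ has only one cone, and $B_V=e_V$. For any complete pointed fan $\Sigma$ with $\gamma_\Sigma=\sum\gamma_iz^i$, the image of $B_0\in M(\Sigma)$ in $M(\langle V\rangle)$ is
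\begin{equation}\label{eq_total}
\sum_{\sigma\in\Sigma}p_{0\sigma}\,\alpha^{n-\dim\sigma}\,e_V=v^{-n}h_\Sigma(v^2)\,e_V=\sum_i\gamma_i\,\beta^{n-2i}\,B_V.
\end{equation}
The powers of $\beta$ are linearly independent. So if $\Sigma$ is guillotine, Proposition~\ref{prop_positive} shows that all $\gamma_i$ are nonnegative.

Now let $\pi:\Sigma\to\Delta$ be a refinement between guillotine fans. It is positive by Lemma~\ref{lem_restrict}, Proposition~\ref{prop_positive}, and Lemma~\ref{lem_local}. The coefficient of $B_0$ in $\pi_*B_0$ equals the coefficient of $e_0$, which is $1$. So $\pi_*B_0-B_0\in M^+(\Delta)$. By Proposition~\ref{prop_positive}, the image of this element in $M(\langle V\rangle)$ lies in $\Nbb[\beta]B_V$. By \eqref{eq_total}, this says that $\gamma_\Sigma-\gamma_\Delta\ge0$.
\end{proof}

\begin{example}
Let $\Sigma$ be the fan in $\Rbb^4$ defined by the coordinate hyperplanes and $x_1+x_2+x_3+x_4=0$. Pushing $B_0$ forward to the orthant fan gives $B_0+\sum\mu(0,F_0)B_F$, where $F$ runs over the cones that are cut by the fifth hyperplane. Twelve two-dimensional cones are cut, each with $\mu(0,F_0)=1$. The only other nonzero terms come from the six orthants with two positive coordinates. For these, $F_0$ is the cone over a square and $\mu(0,F_0)=1$. Each $B_F$ maps to $\beta^{4-\dim F}B_V$, so $\gamma_\Sigma=1+12z+6z^2$.
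\end{example}

\section{Congruence-uniformity and $\gamma$-positivity}\label{sec_cu}

A finite lattice $L$ is \textbf{congruence-uniform} if it can be obtained from the one-element lattice by a sequence of interval doublings; see \cite{day} or \cite[Section 3.3]{gm}. Undoing a doubling is a lattice homomorphism that identifies the two copies of each doubled element. So there are surjective lattice homomorphisms
\begin{equation}\label{eq_tower}
L=L_m\longrightarrow L_{m-1}\longrightarrow\cdots\longrightarrow L_0
\end{equation}
whose fibers have at most two elements, with $L_0$ the one-element lattice.

\begin{theorem}\label{thm_cu}
Let $\Sigma$ be a complete pointed fan, and let $L$ be a lattice on its set of maximal cones. Suppose that the union of the cones in each interval of $L$ is convex. If $L$ is congruence-uniform, then $\Sigma$ is a guillotine fan, and hence is $\gamma$-positive.
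\end{theorem}

\begin{proof}
Fix a sequence \eqref{eq_tower}. The preimage in $L$ of an element $x\in L_i$ is an interval, so its union $K(x)$ is a convex polyhedral cone of dimension $n$. We show by descending induction on $i$ that $\Sigma|_{K(x)}$ is guillotine. The case $i=m$ is trivial, and the case $i=0$ is the assertion.

Let $i<m$. If $x$ has only one preimage $y\in L_{i+1}$, then $K(x)=K(y)$. Otherwise $x$ has two preimages $y$ and $y'$, and $K(x)=K(y)\cup K(y')$. The convex cones $K(y)$ and $K(y')$ have disjoint nonempty interiors, so a linear hyperplane $H$ separates them. This hyperplane cuts $K(x)$, and the two halves are $K(y)$ and $K(y')$. Each cone of $\Sigma|_{K(x)}$ is a face of a maximal cone contained in one of the halves, so it is not cut by $H$. By induction, Definition~\ref{def_guillotine} ii) is satisfied.
\end{proof}

In the next corollary, the field $\Bbbk$ is arbitrary.

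\begin{corollary}\label{cor_anyfield}
Let $\Lambda$ be a $\tau$-tilting finite algebra over any field. Then $\Sigma(\Lambda)$ is a guillotine fan, and $\gamma_\Lambda\ge\gamma_{\Lambda/I}\ge0$ for every proper ideal $I$ of $\Lambda$.
\end{corollary}

\begin{proof}
The lattice $\tors(\Lambda)$ is congruence-uniform by \cite{dirrt}. The convexity of its intervals is known, and we include the argument. For $\theta\in\Rbb^n$ and a module $M$, define $\theta(M)$ by extending $[P]\mapsto\dim_\Bbbk\Hom_\Lambda(P,M)$ linearly. Given torsion classes $\Ucal\subseteq\Vcal$, consider the closed convex set
$$K=\{\theta:\ \theta(M)\ge0\text{ for all }M\in\Ucal,\ \ \theta(M)\le0\text{ for all }M\in\Vcal^\perp\}.$$
Let $\theta$ lie in the interior of the maximal cone of a torsion class $\Tcal$. By Theorem~\ref{thm_gfan} c), $\theta$ is positive on the nonzero modules of $\Tcal$ and negative on those of $\Tcal^\perp$. So $\theta\in K$ if $\Ucal\subseteq\Tcal\subseteq\Vcal$. Conversely, if $\theta\in K$, then $\Ucal\cap\Tcal^\perp=0$ and $\Tcal\cap\Vcal^\perp=0$. As torsion classes are closed under quotients, this gives $\Ucal\subseteq\Tcal\subseteq\Vcal$. The convex set $K$ has nonempty interior, so it is the closure of its interior. It follows that $K$ is the union of the maximal cones in the interval $[\Ucal,\Vcal]$. By Theorem~\ref{thm_cu}, $\Sigma(\Lambda)$ is guillotine and $\gamma$-positive. The same holds for $\Sigma(\Lambda/I)$.

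Suppose that $I\subseteq\rad\Lambda$. A rigid presentation remains rigid modulo $I$, because homomorphisms between projectives lift. So each cone of $\Sigma(\Lambda)$ lies in a cone of $\Sigma(\Lambda/I)$, and Theorem~\ref{thm_guillotine} gives $\gamma_\Lambda\ge\gamma_{\Lambda/I}$.

For general $I$, put $J=I\cap\rad\Lambda$. The ideal $I/J$ of $\Lambda/J$ maps isomorphically onto an ideal of $\Lambda/\rad\Lambda$. It is therefore a semisimple algebra with its own identity element, and $\Lambda/J\cong\Lambda/I\times I/J$. Hence $\gamma_\Lambda\ge\gamma_{\Lambda/J}=\gamma_{\Lambda/I}$.
\end{proof}

In particular, the lower bound of Corollary~\ref{cor_bounds} holds over any field.

Theorem~\ref{thm_cu} also applies to lattice quotients that do not come from algebras. Let $\Theta$ be a lattice congruence on the weak order of a finite Coxeter group $W$. Reading \cite{reading} showed that the unions of the chambers in the classes of $\Theta$ are the maximal cones of a complete fan, and that the union of each interval of $W/\Theta$ is convex. Let $\mathcal{F}_\Theta$ be the pointed fan obtained by dividing this fan by its smallest cone.

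\begin{corollary}
The fan $\mathcal{F}_\Theta$ is $\gamma$-positive for every finite Coxeter group $W$ and every lattice congruence $\Theta$ on its weak order.
\end{corollary}

\begin{proof}
The weak order is congruence-uniform \cite{clm}, and so is every lattice quotient of a finite congruence-uniform lattice \cite{day,fjn}. Apply Theorem~\ref{thm_cu} to $W/\Theta$.
\end{proof}

\section{Two auxiliary lemmas}\label{sec_aux}

\begin{lemma}\label{lem_restrict}
Let $\Sigma$ be a guillotine subdivision of a cone $C$, and let $K$ be a cone that is a union of cones of $\Sigma$. Then $\Sigma|_K$ is a guillotine subdivision of $K$.
\end{lemma}

\begin{proof}
We use induction on the number of cones of $\Sigma$. Suppose $\Sigma=\langle C\rangle$. A point in the relative interior of $K$ lies in some face $F$ of $C$ with $F\subseteq K$. A face containing such a point contains all of $K$. So $K=F$ and $\Sigma|_K=\langle K\rangle$.

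Otherwise let $H$ be a hyperplane as in Definition~\ref{def_guillotine} ii). If $H$ does not cut $K$, then $K$ lies in $C_+$ or $C_-$, and the induction hypothesis applies. If $H$ cuts $K$, then $\Sigma|_K$ refines the split of $K$ along $H$. So $K_\pm$ is a union of cones of $\Sigma|_{C_\pm}$. By induction, $\Sigma|_{K_+}$ and $\Sigma|_{K_-}$ are guillotine, and hence so is $\Sigma|_K$.
\end{proof}

The last lemma is due to Aisbett and to Volodin. We give a proof because we need the statement about links.

\begin{lemma}\cite{aisbett,volodin}\label{lem_av}
Let $\Delta$ be obtained from the orthant fan by $s$ edge subdivisions, and regard it as a simplicial sphere. Then there is a graph $G$ with $s$ vertices whose clique polynomial is $\gamma_\Delta$. Moreover, the $\gamma$-polynomial of the link of any face of $\Delta$ is the clique polynomial of an induced subgraph of $G$.
\end{lemma}

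\begin{proof}
We show by induction on $s$ that $\Delta$ is flag, and that there are a graph $G$ and sets $S(u)$ of vertices of $G$, one for each vertex $u$ of $\Delta$, with the following property. For each face $\sigma$, the polynomial $\gamma_{\lk\sigma}$ is the clique polynomial of the subgraph induced on $S(\sigma):=\bigcap_{u\in\sigma}S(u)$. Here $S(\emptyset)$ is the whole vertex set. For $s=0$, all links have $\gamma$-polynomial $1$, and we take $G$ empty.

Let $\Delta'$ be the subdivision of $\Delta$ at the edge $e=\{x,y\}$, with new vertex $w$. Each face $\rho\cup e$ with $\rho\in\lk e$ is replaced by $\rho\cup\{w\}$, $\rho\cup\{w,x\}$, and $\rho\cup\{w,y\}$. Hence $h_{\Delta'}=h_\Delta+t\,h_{\lk e}$, that is,
\begin{equation}\label{eq_edge}
\gamma_{\Delta'}=\gamma_\Delta+z\,\gamma_{\lk e}.
\end{equation}
A clique of $\Delta'$ does not contain both $x$ and $y$. It becomes a clique of $\Delta$ when $w$, if present, is replaced by $x$ and $y$. So $\Delta'$ is flag.

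Let $N$ be the vertex set of $\lk e$. Form $G'$ from $G$ by adding a vertex $w$ joined to the vertices of $S(e)$. Put $S'(w)=S(e)$, put $S'(u)=S(u)\cup\{w\}$ for $u\in N$, and put $S'(u)=S(u)$ for the other vertices $u$. Let $\sigma$ be a face of $\Delta'$. The symbol $\lk$ continues to denote links in $\Delta$.

If $w\in\sigma$, put $\rho=\sigma\setminus\{w,x,y\}$. The link of $\sigma$ in $\Delta'$ is $\lk(\rho\cup e)$ or its suspension, and these have the same $\gamma$-polynomial. Correspondingly, $S'(\sigma)=S(\rho\cup e)$.

If $\sigma\subseteq N$, then $\sigma\in\lk e$ because $\Delta$ is flag. The link of $\sigma$ in $\Delta'$ is the subdivision of $\lk\sigma$ at $e$. By \eqref{eq_edge} applied to $\lk\sigma$, its $\gamma$-polynomial is $\gamma_{\lk\sigma}+z\,\gamma_{\lk(\sigma\cup e)}$. This is the clique polynomial of $S'(\sigma)=S(\sigma)\cup\{w\}$, since the neighbors of $w$ in this set form $S(\sigma\cup e)$.

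In the remaining case, $w\notin\sigma$ and $\sigma\not\subseteq N$, so $S'(\sigma)=S(\sigma)$. If $\sigma\cup e$ is not a face of $\Delta$, the link of $\sigma$ is unchanged. If it is a face, then $\sigma$ contains exactly one of $x$ and $y$, and the link changes only by renaming the other one as $w$.
\end{proof}

\end{document}
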